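# Top cohomology pairs and branched Kähler–Einstein metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Hitchin–Kobayashi correspondence for pairs consisting of an ample line bundle $L$ on a projective $n$-fold and a class in $H^n(X,L^{-1})$. It contains both the Narasimhan–Seshadri theorem in rank two and the uniform Yau–Tian–Donaldson theorem for Fano manifolds. We also prove that a very general class is stable when $n\ge2$ and $L$ is a high power of an ample bundle. As a result, every projective manifold of dimension at least two carries large families of Kähler–Einstein metrics of positive Ricci curvature with cone angle $4\pi$, in the sense of currents, along smooth divisors.

## §1. Introduction

Let $X$ be a connected complex projective manifold of dimension $n$. There are two model situations in which algebraic stability decides the existence of a special metric. One is the Hitchin–Kobayashi correspondence for bundles, which on a curve is the theorem of Narasimhan and Seshadri [NS]. The other is the Yau–Tian–Donaldson correspondence for Fano manifolds [CDS], [BBJ].

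Bradlow and García-Prada [BGP] proposed to extend the first of these to *$p$-cohomology triples* $(E_1,E_2,\Phi)$, where $\Phi\in H^p(X,\mathrm{Hom}(E_2,E_1))$. They wrote down equations and a stability condition for every $p$. For $p=1$ and a range of parameters they proved a correspondence, as did Daskalopoulos, Uhlenbeck and Wentworth [DUW]. For $p\ge2$ the proposal has to be changed, since it admits no stable objects (Proposition 2.1). The difficulty is that a higher class dies on subsheaves of $E_2$ which the degree cannot distinguish from $E_2$.

In this paper we find a correspondence in the top degree, for the triples $(\mathcal O_X,L,\Phi)$ with $L$ ample. Degree is replaced by volume, and mean curvature by the Monge–Ampère operator. The unknown is a metric on $L$ whose curvature $\omega_u$ has volume form equal to the pointwise squared norm of the harmonic representative of $\Phi$. Then
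$$\mathrm{Ric}\,\omega_u=\omega_u-[D],\qquad D\in|K_X+L|,\tag{1.1}$$
where $D$, the zero divisor of the harmonic form, is not prescribed. We call $\omega_u$ a *branched Kähler–Einstein metric*. When $D$ is smooth, (1.1) is the equation for cone angle $4\pi$. We use this term in the sense of currents and do not study the asymptotics along $D$.

We attach an algebraic threshold $\delta(\Phi)$ to the class and prove the following.

1. The equations have exactly one solution if and only if $\delta(\Phi)>1$, and they have none if $\delta(\Phi)<1$ (Theorem 3.1).
2. Let $n\ge2$ and $L=kL_0$, with $L_0$ ample and $k$ large. Then $\delta(\Phi)>1$ for very general $\Phi$, and $D$ is smooth for a non-empty open set of classes (Theorem 4.1). Thus $c_1(L)$ contains a family of real dimension $2h^0(K_X+L)-2$ of solutions of (1.1) with $D$ smooth.
3. Equation (1.1) has no solution when $D$ is a quintic curve in $\mathbb P^2$ or a cubic surface in $\mathbb P^3$ (Proposition 3.9).

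We do not treat higher rank or the degrees $1<p<n$, and we do not decide existence when $\delta(\Phi)=1$.

For non-positive curvature, Kähler–Einstein metrics with angles above $2\pi$ go back to Yau [Y]. For positive curvature, the existence theorems of [JMR] and [BBJ] require angles at most $2\pi$. On curves, Li, Song and Xu [LSX] used the Narasimhan–Seshadri theorem to obtain branched spherical metrics from stable extensions. Theirs is the closest earlier result known to us. The recent correspondence of [KSY] for complexes is of a different kind, in that the higher extension classes impose no condition on its scalar equation.

*Remark.* Our functional is convex by Berndtsson's theorem [B1]. Its leading term is a global version of the $\xi$-Bergman kernel of Bao and Guan (cf. [BGY]), and Berman [Be] studied a determinantal analogue. In §3.3 we follow the variational method of [BBJ], in the form given by Darvas and Zhang [DZ]. Families of shifted valuations appear in [BoJ]. The degeneration in §4.2 draws on [WN2] and on the semicontinuity argument of [BL].

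## §2 Top Cohomology Pairs

### §2.1 The basics

In [BGP], a subtriple of $(E_1,E_2,\Phi)$ consists of coherent subsheaves $E_i'\subset E_i$ and a class in $\mathrm{Ext}^p(E_2',E_1')$ with the same image as $\Phi$ in $\mathrm{Ext}^p(E_2',E_1)$. Its defect is a fixed linear combination of the degrees and ranks of the $E_i'$, chosen to vanish on the whole triple. Stability means that every proper non-zero subtriple has negative defect.

**Proposition 2.1.** *If $2\le p\le n$, no $p$-cohomology triple with $E_1,E_2\neq0$ is stable in this sense.*

*Proof.* Let $I$ be the ideal of the intersection $Z$ of two general hyperplane sections. Since $X\setminus Z$ is a union of two affine sets, Deligne's formula gives
$$\varinjlim_m\mathrm{Ext}^p(I^mE_2,E_1)=H^p(X\setminus Z,\mathrm{Hom}(E_2,E_1))=0.$$
Hence $(0,I^mE_2,0)$ is a subtriple for large $m$, and so is $(E_1,0,0)$. As $I^mE_2$ has the rank and degree of $E_2$, their defects add up to zero. ∎

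The equations of [BGP] do have solutions, for example a constant $(0,p)$-form on an abelian variety with $E_1=E_2=\mathcal O$. If one admits only saturated subsheaves, then for line bundles the stability condition is the same for all $\Phi\ne0$.

**Definition 2.2.** *A **top cohomology pair** consists of an ample line bundle $L$ and a non-zero class $\Phi\in H^n(X,L^{-1})$.*

By Kodaira vanishing, this is the only degree in which $L^{-1}$ has cohomology. Set $W=H^0(X,K_X+L)$. By Serre duality $\Phi$ is a linear functional on $W$. For an ideal $I$, the triple $(0,I\otimes L,0)$ is a subtriple exactly when $\Phi$ vanishes on the sections of $K_X+L$ which lie in $I$.

### §2.2 Stability with parameters

A divisorial valuation is $v=c\,\mathrm{ord}_F$, where $c>0$ is real and $F$ is a prime divisor on a smooth projective birational model $\pi:X'\to X$. Its log discrepancy is $A(v)=c(1+\mathrm{ord}_FK_{X'/X})$.

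**Definition 2.3.** *A **weighted subpair** of $(L,\Phi)$ is a finite family of divisorial valuations $v_i$ and numbers $b_i>0$ such that $\Phi(s)=0$ for every $s\in W$ satisfying*
$$v_i(s)+A(v_i)>b_i\quad\text{for all }i.\tag{2.2.1}$$

Fix $\lambda>0$ and a model carrying all the $v_i$. Let $R_x$ be the least effective real divisor with $\lambda v_i(R_x)\ge b_i+x$ for all $i$, and set
$$\mathrm{vol}_\lambda(x)=\mathrm{vol}(\pi^*L-R_x)/L^n .$$
This is the limiting proportion of $H^0(mL)$ on which $\min_i(\lambda v_i/m-b_i)\ge x$. It is non-increasing and equals $1$ for $x\ll0$. It is positive exactly on an interval $(-\infty,T_\lambda)$, where its $n$-th root is concave [LM].

**Definition 2.4.** *The **defect** of the weighted subpair is the mean of this distribution,*
$$\theta_\lambda=T_\lambda+\int_{-\infty}^{T_\lambda}(\mathrm{vol}_\lambda(x)-1)\,dx .$$
*It is non-decreasing in $\lambda$. Set*
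$$\delta(\Phi)=\sup\{\lambda:\theta_\lambda\le0\text{ for all weighted subpairs}\}.$$
*The pair is **$\lambda$-stable** if $\delta(\Phi)>\lambda$, and **stable** if $\delta(\Phi)>1$.*

**Lemma 2.5.** *If $T=T_\lambda>0$ and $\theta_\lambda\ge-T$, then $\mathrm{vol}_\lambda(T/2)\ge8^{-n}/2$. Moreover, for $c>1$,*
$$\theta_{c\lambda}\ge\theta_\lambda+(c-1)8^{-n}T/4 .$$

*Proof.* Markov's inequality gives $\mathrm{vol}_\lambda(-3T)\ge1/2$, and concavity gives the first claim. We have $\mathrm{vol}_{c\lambda}\ge\mathrm{vol}_\lambda$, and $\mathrm{vol}_{c\lambda}(cx)\ge\mathrm{vol}_\lambda(x)$ for $x\ge0$. Thus $\theta_{c\lambda}\ge\theta_\lambda+(c-1)\int_0^\infty\mathrm{vol}_\lambda$. ∎

**Remarks.**

(1) Let $L=-K_X$. Then $W$ is spanned by a nowhere vanishing section, and a family is a weighted subpair exactly when $b_i\ge A(v_i)$ for some $i$. Discarding the other members can only increase the defect. Hence $\delta(\Phi)$ is the usual $\delta$-invariant of the Fano manifold [BlJ].

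(2) Let $n=1$ and $d=\deg L$. Let $r$ be the least degree of an effective divisor $\sum m_ix_i$ for which $L(-\sum m_ix_i)$ lifts to the extension defined by $\Phi$. The family $(\mathrm{ord}_{x_i}/m_i,1)$ has defect $\lambda d/2r-1$. Conversely, by concavity $\theta_\lambda>0$ forces $\mathrm{vol}_\lambda(0)>1/2$, and hence $r<\lambda d/2$. So $\delta(\Phi)=2r/d$. Thus $\lambda$-stability is the $\alpha$-stability of [BGP] with $\alpha=(\lambda-1)d$, and stability is slope stability of the extension.

### §2.3 Metric equations

Put $dd^c=\frac i{2\pi}\partial\bar\partial$. Fix a smooth metric $H$ on $L$ with Kähler curvature $\omega\in c_1(L)$, and write $\omega_u=\omega+dd^cu$ and $\mathrm{MA}(u)=\omega_u^n/L^n$. For $s\in W$, let $|s|^2$ denote the measure $i^{n^2}s\wedge\bar s\,H$. A weight $\psi$ defines a Hermitian norm $\|s\|_\psi^2=\int|s|^2e^{-\psi}$ on $W$, and a dual norm on $W^*$.

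**Definition 2.6.** *For $0<\lambda\le1$, a **solution** for $(L,\Phi)$ is a bounded $\omega$-psh function $u$ and a section $s\in W$ such that*
$$\mathrm{MA}(u)=|s|^2e^{-\lambda u},\tag{2.3.1a}$$
$$\Phi=\langle\,\cdot\,,s\rangle_{\lambda u}.\tag{2.3.1b}$$

Equation (b) says that $s$ is, up to a universal constant, the conjugate Hodge dual of the harmonic representative of $\Phi$ for the metric $He^{-\lambda u}$. With $D=\mathrm{div}\,s$, equation (a) gives
$$\mathrm{Ric}\,\omega_u=\lambda\omega_u+(1-\lambda)\omega-[D].\tag{2.3.2}$$
By a solution of (1.1) we mean a solution of (a) with $\lambda=1$. Such a metric determines a class $\Phi$, up to scale, through (b). For $n=1$ these are the equations of [BGP] for an extension of line bundles.

### §2.4 Results from pluripotential theory

Let $E$ be the Monge–Ampère energy, that is, the primitive of $\mathrm{MA}$ with $E(0)=0$. Let $\mathcal E^1$ be the space of $\omega$-psh functions with $E>-\infty$. Put $J(u)=\sup u-E(u)$, and let $P(f)$ be the largest $\omega$-psh function below $f$. A path $u_t$ is *psh* if it is $\omega$-psh jointly in $(x,\tau)$, where $t=\tau+\bar\tau$. Constants $C$ may change from line to line, and $C_n$ depends only on $n$. We use the following known results.

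**(P1)** [BBGZ], [BBEGZ]. The energy is upper semicontinuous, and $E(u')-E(u)\le\int(u'-u)\mathrm{MA}(u)$. Elements of $\mathcal E^1$ have zero Lelong numbers. The sets $\{|\sup u|\le R,\ J(u)\le R\}$ are compact in $L^1$, and on them $u\mapsto e^{-pu}\in L^1$ is continuous for each $p>0$. If $f$ is continuous, and $u$ is continuous or in $\mathcal E^1$, then $E(P(u+tf))$ has derivative $\int f\,\mathrm{MA}(P(u))$ at $t=0$. The measure $\mathrm{MA}(P(f))$ is carried by $\{P(f)=f\}$.

**(P2)** [Da], [BBJ, §1]. The space $\mathcal E^1$ has a metric $d_1$, in which convergence means convergence in $L^1$ together with convergence of $E$. One has $|E(u)-E(u')|\le d_1(u,u')$, with equality if $u\le u'$, and $\int|u|\mathrm{MA}(0)\le C_nd_1(0,u)$. It follows that
$$J(u)\le C_n\big(J(u')+d_1(u,u')\big)+C.\tag{2.4.1}$$
Any two points are joined by a maximal psh path, called the geodesic. It has constant speed and $E$ is affine on it. If $u_0=0$, then $\sup u_t$ is linear. If the ends are bounded, the geodesic is uniformly Lipschitz in $t$ and solves the homogeneous Monge–Ampère equation.

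**(P3)** [B1], with decreasing regularization. Let $\lambda\le1$, let $u_\tau\in\mathcal E^1$ be jointly $\omega$-psh, and let $\Phi_\tau\in W^*$ be holomorphic in $\tau$. Then $\log\|\Phi_\tau\|^2_{\lambda u_\tau}$ is subharmonic.

**(P4)** [Ko], [BBEGZ, Appendix B], [Wa]. If $u\in\mathcal E^1$ satisfies (2.3.1a), then $u$ is continuous, $\omega_u\le C\omega$, and $u$ is smooth off $D$. All these estimates are uniform when $s$, $|\sup u|$ and $J(u)$ are bounded, the interior ones on sets where $|s|$ is bounded below.

**(P5)** [RWN], [DZ, §3]. A *ray* is a psh path $(u_t)_{t>0}$ in $\mathcal E^1$ with $u_t\le Ct$ and $u_t\to0$ in $L^1$ as $t\to0$. Put $T=\lim_{t\to\infty} t^{-1}\sup u_t$. For $y<T$, the function $\hat u_y=\inf_t(u_t-ty)$ is $\omega$-psh and non-positive, and it is concave and non-increasing in $y$. One has $u_t=\sup_y(\hat u_y+ty)$ and
$$\lim_{t\to\infty}\frac{E(u_t)}t=T+\int_{-\infty}^T(\mathrm{mass}(\hat u_y)-1)\,dy.\tag{2.4.2}$$
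Here mass means the total non-pluripolar mass of $\mathrm{MA}$. It is monotone [WN1], and the largest non-pluripolar mass in a big class is its volume [BEGZ].

**(P6)** [BFJ], [DZ, §2.2]. For $\psi$ quasi-psh and $0\ne s\in W$,
$$\sup\{c:\|s\|_{c\psi}<\infty\}=\inf_v\frac{v(s)+A(v)}{v(\psi)},$$
where $v(\psi)$ is the generic Lelong number, normalized by $v(\log|f|^2)=v(f)$. By Skoda's integrability theorem, $v(\psi)\le\nu(\psi)A(v)$, where $\nu(\psi)$ is the largest Lelong number of $\psi$ on $X$.

## §3 Hitchin–Kobayashi Correspondence

**Theorem 3.1.** *Let $(L,\Phi)$ be a top cohomology pair, and let $0<\lambda\le1$.*

1. *The pair is $\lambda$-stable if and only if (2.3.1) has exactly one solution.*
2. *If there is a solution, then $\delta(\Phi)\ge\lambda$, and all solutions have the same section $s$.*
3. *If $\lambda<1$, there is at most one solution.*

*Moreover, $\lambda$-stability is an open condition on $\Phi$, and on this open set the solution depends continuously on $\Phi$.*

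### §3.1 The functional

Define
$$\mathcal L_\lambda(u)=\lambda^{-1}\log\|\Phi\|^2_{\lambda u},\qquad\mathcal D_\lambda=\mathcal L_\lambda-E.\tag{3.1.1}$$
We drop $\lambda$, or write $\mathcal D_\Phi$, when convenient. The functional $\mathcal L$ is non-decreasing, and $\mathcal D$ is unchanged by adding constants. For $\lambda\le1$, $\mathcal D$ is convex on geodesics by (P3). We call it *coercive* if $\mathcal D\ge\epsilon J-C$ for some $\epsilon>0$.

Let $G$ be a finite group, possibly trivial, acting on $(X,L)$ and preserving $H$ and the line $\mathbb C\Phi$. Let $\mathcal E^1_G$ be the set of invariant potentials. In §3.1 and §3.2 we assume $\lambda\le1$.

**Lemma 3.2.** *A solution minimizes $\mathcal D$ on $\mathcal E^1$ and has $\mathcal L(u)=0$. Conversely, a minimizer on $\mathcal E^1_G$ with $\mathcal L(u)=0$ is a solution.*

*Proof.* Define $s$ by (2.3.1b), and put $\mu_u=|s|^2e^{-\lambda u}/\|s\|_{\lambda u}^2$. Differentiating the Gram matrix shows that the derivative of $\mathcal L$ in a bounded direction $f$ is $\int f\,d\mu_u$.

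A solution has $\|\Phi\|_{\lambda u}=\|s\|_{\lambda u}=1$ and $\mu_u=\mathrm{MA}(u)$. Along the geodesic from $u$ to a bounded $u'$, the initial derivative of $\mathcal L$ is therefore $\int\dot u\,\mathrm{MA}(u)$. By (P1) this is at least $E(u')-E(u)$. Convexity gives $\mathcal D(u')\ge\mathcal D(u)$, and decreasing approximation extends this to $\mathcal E^1$.

Let $u$ minimize on $\mathcal E^1_G$, and let $f$ be continuous and invariant. Then
$$\mathcal L(u+tf)-E(P(u+tf))\ge\mathcal D(P(u+tf))\ge\mathcal D(u).$$
Differentiating at $t=0$ shows that the invariant measures $\mu_u$ and $\mathrm{MA}(u)$ agree. Now apply (P4). ∎

**Lemma 3.3.**

1. *If there is exactly one invariant solution, then $\mathcal D$ is coercive on $\mathcal E^1_G$.*
2. *Suppose $\mathcal D_\Phi$ is coercive on $\mathcal E^1_G$. Then so is $\mathcal D_{\Phi'}$, with uniform constants, for all nearby $\Phi'$ spanning an invariant line. Each such $\Phi'$ has an invariant solution.*
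3. *In (2), as $\Phi'\to\Phi$, these solutions subconverge to an invariant solution for $\Phi$. The convergence is uniform on $X$ and smooth away from the limiting divisor.*

*Proof.* (1) Let $u$ be the solution. If $\mathcal D$ is not coercive, (2.4.1) gives invariant $u_j$ with $E(u_j)=E(u)$, $d_j=d_1(u,u_j)\to\infty$ and $\mathcal D(u_j)\le o(d_j)$. Let $w_j$ be the point at distance $1$ from $u$ on the geodesic to $u_j$. By convexity, $\mathcal D(w_j)\to\mathcal D(u)$.

By (P1), a subsequence converges in $L^1$ to some $w$ with $\mathcal L(w)=0$ and $E(w)\ge E(u)$. Minimality forces $E(w)=E(u)$, so the convergence holds in $d_1$. Thus $w$ is a solution at distance $1$ from $u$, a contradiction.

(2) Choose $R$ such that $\mathcal D_\Phi\ge\mathcal D_\Phi(0)+2$ where $J=R$. On $\{\sup u=0,\ J\le R\}$ the norms $\|\cdot\|_{\lambda u}$ are uniformly equivalent. Hence $\mathcal D_{\Phi'}\ge\mathcal D_{\Phi'}(0)+1$ where $J=R$, for $\Phi'$ near $\Phi$. Convexity along geodesics from $0$ gives $\mathcal D_{\Phi'}\ge J/R-C$. A minimizer exists by (P1).

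(3) The solutions have bounded $J$. Since $\mathcal L(u)=0$, also $\sup u$ and $s$ are bounded. Apply (P4). ∎

### §3.2 Uniqueness

On a Fano manifold, two Kähler–Einstein metrics differ by an automorphism. In our setting they differ by the flow of a vector field with poles, so there is no group to appeal to. We show nevertheless that two solutions lie on a complete line of solutions.

Write a Kähler form as $\frac i{2\pi}g_{i\bar j}dz^i\wedge d\bar z^j$, and put $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$. By a *Killing potential* we mean a real function $h$ with holomorphic $(1,0)$-gradient and $\Delta h=-h$.

**Proposition 3.4.** *Suppose there are two distinct solutions. Then $\lambda=1$, they have the same section $s$, and $\mathcal D$ is not coercive. Each of the two metrics has a non-zero Killing potential on $X\setminus D$, which can be taken invariant if both solutions are invariant.*

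*Proof.* By convexity and Lemma 3.2, the geodesic joining them consists of solutions $(u_t,s_t)$.

*Step 1: the section is constant.* Let $\Xi\in W^*$, let $a(\tau)$ be holomorphic, and let $\epsilon$ be real. By (P3), the function
$$\|\Phi+\epsilon a\Xi\|^2_{\lambda u_t}=1+2\epsilon\,\mathrm{Re}\big(a\,\Xi(s_t)\big)+O(\epsilon^2)$$
is subharmonic in $\tau$. Both signs of $\epsilon$ are allowed, so $a\,\Xi(s_t)$ is harmonic. Taking $a=1$ and $a=\tau$ shows that $\Xi(s_t)$ is holomorphic. It depends only on $\tau+\bar\tau$, so it is constant. Write $s_t=s$.

*Step 2: a holomorphic vector field.* The estimates (P4) are uniform in $t$. Off $D$, the difference $u_t-u_{t'}$ solves a homogeneous linear elliptic equation with locally uniformly smooth coefficients. Hence all space derivatives of $u_t$ are Lipschitz in $t$ there.

Put $h_t=\dot u_t$. After mollification, the homogeneous Monge–Ampère equation gives $\dot h_t=|\partial h_t|^2$ as distributions, the norm being that of $\omega_{u_t}$. By induction, $u_t$ is smooth in all variables off $D$, up to the ends of the segment.

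Differentiating (2.3.1a) twice gives
$$(\Delta+\lambda)h=0,\qquad(\Delta+\lambda)\dot h=|h_{i\bar j}|^2 .$$
Let $\xi$ be the $(1,0)$-gradient of $h$. Bochner's formula and (2.3.2) give
$$(\Delta+\lambda)|\partial h|^2=|h_{i\bar j}|^2+|\bar\partial\xi|^2+(1-\lambda)|\xi|^2_\omega .$$
Thus $\xi$ is holomorphic and $(1-\lambda)\xi=0$. Differentiating $\xi^ig_{i\bar j}=h_{\bar j}$ in $t$, and using $\dot h=\xi h$, shows that $\xi$ is independent of $t$ (cf. [B2]). If $\xi=0$, then $h=0$ and the solutions coincide. So $\lambda=1$, and each $h_t$ is a non-zero Killing potential. It remains to disprove coercivity.

*Step 3: the form $\eta=\xi\lrcorner\,s$ is holomorphic on $X$.* The eigenvalues of $\omega_{u_t}$ relative to $\omega$ are uniformly bounded above, and their product is comparable to $|s|^2/\omega^n$. Hence
$$|\eta|^2_\omega\le C|\xi|^2_{\omega_{u_t}}=C\dot h_t .$$
Integrate in $t$. Since $h_t$ is bounded and $\eta$ is independent of $t$, the form $\eta$ is bounded, and so it extends across $D$. In particular, $X^\circ=\{s\ne0,\ \eta\ne0\}$ is Zariski open.

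*Step 4: continuation to all $t\in\mathbb R$.* Translate $t$ so that $0$ is an interior point of the segment. Let $F_\zeta$ be the local complex flow of $\xi$. From $\dot h=\xi h=\bar\xi h$ we get, for small $t$ and $\zeta$,
$$h_t\circ F_\zeta=h_{t+\zeta+\bar\zeta}.\tag{3.2.1}$$
A Kähler–Einstein metric is real analytic. Hence so is $h_0=-\mathrm{div}\,\xi$, and by (3.2.1) so is $h_t(q)$ near $\{0\}\times X^\circ$.

Fix $p\in X^\circ$, and let $f:S\to X^\circ$ be the universal covering of the leaf of $\xi$ through $p$. There is a holomorphic function $\zeta$ on $S$, vanishing at the base point, with $f_*\partial_\zeta=\xi$. Put $\rho=\zeta+\bar\zeta$.

Composing local flows along a path from the base point to $a\in S$ gives a germ $F_a:(X,p)\to(X,f(a))$. By (3.2.1), the germs $h_{t-\rho(a)}\circ F_a$ at $(\rho(a),p)$ continue the germ of $h$ at $(0,p)$ analytically. Continuation inside the line $\mathbb R\times\{p\}$ is single valued. So $h$ continues along $\rho(S)\times\{p\}$ with the same bound, and
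$$h_0(f(a))=h_{\rho(a)}(p).$$

We claim that $\rho(S)=\mathbb R$. If not, $\rho$ is a non-constant harmonic function bounded on one side. Then $S$ is the disc and $|\rho|$ has a harmonic majorant. The function $\Gamma=\int_0^\rho h_t(p)\,dt$ satisfies $|\Gamma|\le C|\rho|$ and $\Gamma_{\zeta\bar\zeta}=|\xi|^2\circ f$. Therefore
$$f^*\omega=dd^c(\Gamma-u_0\circ f),$$
and this potential has a harmonic majorant. That is, $f$ has bounded Nevanlinna characteristic.

Rational functions on $X$ which are regular at $p$ therefore pull back to quotients of bounded holomorphic functions. By the theorems of Fatou and Riesz, $f$ has a radial limit along almost every radius, and almost none of these limits lie in the algebraic set $X\setminus X^\circ$. Take a radius whose limit lies in $X^\circ$. The tail of its image stays in a flow box, and hence in one plaque, so it converges in the topology of the leaf. Since $f$ is a covering of the leaf, the radius converges inside the disc. This is absurd, and the claim follows.

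The continuations for different $p$ agree by analyticity in $t$. We obtain a bounded real analytic function $h$ on $\mathbb R\times X^\circ$.

*Step 5: a line of solutions.* Put $u_t=u_0+\int_0^th$ for all $t\in\mathbb R$. Equation (2.3.1a) persists on $X^\circ$ by analyticity. So $\omega_{u_t}$ never degenerates there, and it stays positive. Being bounded, $u_t$ extends to an $\omega$-psh solution of (2.3.1a) on $X$.

The identities of Step 2 also persist. In particular, $\mathrm{div}\,\xi=-h_t$ gives, for $\sigma\in W$,
$$d\big(\eta\wedge\bar\sigma\,He^{-u_t}\big)=-h_t\,s\wedge\bar\sigma\,He^{-u_t}\quad\text{on }X^\circ .$$
The form in brackets is bounded, and $X\setminus X^\circ$ has real codimension at least two. By Stokes' theorem, $\langle s,\sigma\rangle_{u_t}$ is constant in $t$. Thus $(u_t,s)$ solves (2.3.1) for every real $t$.

If $\mathcal D$ were coercive, the $u_t$ would be uniformly bounded above. This is impossible, since $t\mapsto u_t(p)$ is strictly convex on $\mathbb R$ for $p\in X^\circ$. ∎

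### §3.3 Rays and subpairs

We first show that coercivity implies stability.

**Lemma 3.5.** *Let $(v_i,b_i)$ be a weighted subpair, $\lambda>0$ and $x\in\mathbb R$. Let $\psi_y\le0$ be a family of $\omega$-psh functions with*
$$\lambda v_i(\psi_y)\ge b_i+y-x\quad\text{for all }i,y.\tag{3.3.1}$$
*If $u_t=\sup_y(\psi_y+ty)$ almost everywhere, then $\mathcal L_\lambda(u_t)\le xt+C$ for $t>0$.*

*Proof.* Write $v_i=c\,\mathrm{ord}_F$, and take a relatively compact coordinate polydisc $(z,z')$ on the model with $F=\{z=0\}$. The Schwarz lemma for psh functions gives
$$\lambda c\,\psi_y\le(b_i+y-x)\log|z|^2+C,$$
uniformly in $y$. So $u_t\le(x-b_i)t+C$ where $|z|^2\le e^{-\lambda ct}$.

For $s\in W$, expand $\pi^*s=\sum s_k(z')z^k\,dz\wedge dz'$ and integrate over this region. We get
$$\|s\|^2_{\lambda u_t}\ge C^{-1}e^{-\lambda xt}q_i(s),\qquad q_i(s)=\sum_{c(k+1)\le b_i}\|s_k\|_{L^2}^2 .$$
Now $q_i(s)=0$ exactly when $v_i(s)+A(v_i)>b_i$. Since $W$ is finite dimensional, Definition 2.3 gives $|\Phi(s)|^2\le C\sum_iq_i(s)$, and the lemma follows. ∎

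**Proposition 3.6.** *Let $\lambda>0$. If $\mathcal D_\lambda$ is bounded below, then $\delta(\Phi)\ge\lambda$. If $\mathcal D_\lambda\ge\epsilon J-C$ with $\epsilon>0$, then $\delta(\Phi)\ge c\lambda$ for some $c=c(n,\epsilon)>1$.*

*Proof.* Given a weighted subpair and $y<T_\lambda$, let $\psi_y$ be the largest non-positive $\omega$-psh function satisfying (3.3.1) with $x=0$. It corresponds to a current with minimal singularities in $\pi^*L-R_y$, so its mass is $\mathrm{vol}_\lambda(y)$. It vanishes for $y\ll0$.

The upper regularization of $\sup_y(\psi_y+ty)$ is a ray with $\hat u_y\ge\psi_y$. By (2.4.2), the slope of $E$ on this ray is at least $\theta_\lambda$. By Lemma 3.5, $\mathcal L_\lambda$ is bounded above on it. This proves the first claim.

For the second, let $u$ be a smooth potential with $\sup u=0$, and put $w_c=P(cu)$ for $c\ge1$. The energy $E(w)$ is the average of the $n+1$ integrals $\int w\,\omega_w^j\wedge\omega^{n-j}/L^n$. Since $w_c\le0$, (P1) gives
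$$\frac d{dc}E(w_c)=\frac1c\int w_c\,\mathrm{MA}(w_c)\ge\frac{n+1}cE(w_c).$$
Hence $E(w_c)\ge-c^{n+1}J(u)$ and $d_1(u,w_c)\le(c^{n+1}-1)J(u)$. Using $c\,\mathcal L_{c\lambda}(u)\ge\mathcal L_\lambda(w_c)$ and (2.4.1), we get
$$c\,\mathcal D_{c\lambda}(u)\ge\big(c-c^{n+1}+\epsilon(C_n^{-1}+1-c^{n+1})\big)J(u)-C.$$
The coefficient is positive for $c$ close to $1$. By decreasing approximation, $\mathcal D_{c\lambda}$ is bounded below on $\mathcal E^1$, and the first claim applies. ∎

For the converse we must extract a finite algebraic object from a ray.

**Lemma 3.7.** *Let $u_t$ be a ray, and let $x_0<x<T$. Suppose that $\Phi(s)=0$ whenever $\|s\|_{\lambda\hat u_{x_0}}<\infty$. Then there is a weighted subpair for which $\psi_y=\hat u_y$ satisfies (3.3.1).*

*Proof.* First, $\nu(\hat u_y)\to0$ as $y\to-\infty$. Indeed, the Lelong numbers at each point decrease to a limit. A positive limit would give $u_1=\sup(\hat u_y+y)$ a positive Lelong number, contrary to (P1). The convergence is uniform by upper semicontinuity and Dini's theorem.

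Each function $y\mapsto v(\hat u_y)$ is convex and non-decreasing. Let $\Phi(s)\ne0$, and set
$$g(y)=\sup_v\frac{\lambda v(\hat u_y)}{v(s)+A(v)} .$$
This function is convex. By (P6), it tends to $0$ at $-\infty$ and $g(x_0)\ge1$. Hence $g(x)>1$.

It follows that the subspaces $\{s:v(s)+A(v)>\lambda v(\hat u_x)\}$, for $v(\hat u_x)>0$, have their intersection inside $\ker\Phi$. Finitely many of them, given by $v_1,\dots,v_r$, have the same intersection.

The convex function $\lambda v_i(\hat u_y)$ is positive at $x$ and tends to $0$ at $-\infty$. So it has a supporting line of positive slope at $x$. Rescale $v_i$ to make this slope $1$, and put $b_i=\lambda v_i(\hat u_x)$. ∎

**Proposition 3.8.** *Let $\lambda\le1$ and $0<\epsilon<1/4$. If $\mathcal D_\lambda-\epsilon J$ is not bounded below, there is a weighted subpair with $T_\lambda>0$ and $\theta_\lambda\ge-4\epsilon T_\lambda$.*

*Proof.* There are $u^j$ with $\sup u^j=0$, $E(u^j)=-t_j\to-\infty$ and $\mathcal L(u^j)\le-(1-\epsilon)t_j$. Join $0$ to $u^j$ by a geodesic parametrized by $[0,t_j]$. A subsequence converges in $L^1_{\rm loc}$ to a psh path $u_t$. By (P1)–(P3),
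$$\sup u_t=0,\qquad E(u_t)\ge-t,\qquad\mathcal L(u_t)\le\mathcal L(0)-(1-\epsilon)t .$$
This holds first for almost all $t$, and then for all $t$ by convexity. Since $0\ge\int u_t\,\mathrm{MA}(0)\ge-t$, the path is a ray, with $T=0$.

If $\Phi(s)\ne0$ and $x_0>-1+\epsilon$, then
$$\|s\|^2_{\lambda\hat u_{x_0}}\ge e^{\lambda x_0t}\|s\|^2_{\lambda u_t}\ge|\Phi(s)|^2e^{\lambda(x_0t-\mathcal L(u_t))}\longrightarrow\infty .$$
So Lemma 3.7 applies with $x=-1+2\epsilon$. For $y<0$, the current $\pi^*\omega_{\hat u_y}-[R_{y-x}]$ is positive. Hence $T_\lambda\ge-x>1/2$ and $\mathrm{mass}(\hat u_y)\le\mathrm{vol}_\lambda(y-x)$. By (2.4.2), $\theta_\lambda\ge-1-x=-2\epsilon$. ∎

*Proof of Theorem 3.1.* Suppose $\mathcal D_\lambda$ is not coercive, and let $c>1$. For small $\epsilon$, Proposition 3.8 and Lemma 2.5 give a weighted subpair with $\theta_{c\lambda}>0$. Hence $\delta(\Phi)\le\lambda$. Together with Proposition 3.6, this shows that $\lambda$-stability is equivalent to coercivity.

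By Lemma 3.3 and Proposition 3.4, coercivity is equivalent to the existence of exactly one solution. Parts (2) and (3) follow from Lemma 3.2 and Propositions 3.4 and 3.6. The last assertion follows from Lemma 3.3. ∎

### §3.4 An example

Let $\mathrm{ev}_x\in W^*$ denote evaluation at $x$, in some trivialization.

**Proposition 3.9.** *Suppose that $L^n>r(n+1)^n$, and that a general class is a linear combination of $r$ point evaluations. Then (1.1) has no solution in $c_1(L)$. In particular, it has no solution when $D$ is a plane quintic or a cubic surface in $\mathbb P^3$.*

*Proof.* If $\Phi=\sum_1^rc_i\,\mathrm{ev}_{x_i}$, then $(\mathrm{ord}_{x_i},n)$ is a weighted subpair. Sections vanishing to order $y$ at all the $x_i$ have volume at least $L^n-ry^n$. Thus
$$\theta_\lambda\ge\frac{\lambda n}{n+1}\Big(\frac{L^n}r\Big)^{1/n}-n,\qquad\delta(\Phi)\le\lambda_0:=(n+1)\Big(\frac r{L^n}\Big)^{1/n}<1 .$$
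Since $\lambda_0$-stability is open, every class has $\delta\le\lambda_0$. Now use Theorem 3.1(2).

A general ternary quintic is a sum of $7$ fifth powers, and a general quaternary cubic is a sum of $5$ cubes (Hilbert and Sylvester; see [AH]). The corresponding bundles are $\mathcal O_{\mathbb P^2}(8)$ and $\mathcal O_{\mathbb P^3}(7)$. The required inequalities are $64>63$ and $343>320$. ∎

## §4 Existence of Stable Pairs

From now on $\lambda=1$ and $n\ge2$. A finite map $X\to\mathbb P^n$ pulls the Fubini–Study metric back to a solution of (1.1). Its class is the trace map, and this is never stable, since automorphisms of $\mathbb P^n$ produce further solutions with the same class. Nevertheless, stable classes are abundant.

**Theorem 4.1.** *There is a constant $\delta_n>1$, depending only on $n$, with the following property. Let $L_0$ be ample on $X$, and let $L=kL_0$ with $k$ sufficiently large.*

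1. *Outside a countable union of algebraic hypersurfaces in $W^*$, one has $\delta(\Phi)\ge\delta_n$. In particular, the stable classes form a dense open set.*
2. *For a non-empty open set of stable classes, the divisor of the solution is smooth.*

Non-proportional classes give distinct metrics (§2.3), so this gives the family described in §1. For the proof we construct one stable pair on $(\mathbb P^1)^n$, and then degenerate almost all of $X$ into copies of it.

### §4.1 A stable pair on a product of lines

Let $d=242$, $Y=(\mathbb P^1)^n$ and $M=\mathcal O(d,\dots,d)$.

**Proposition 4.2.** *There is a stable class $\Psi\in H^n(Y,M^{-1})$.*

*Proof.* Let $\Gamma\subset SU(2)$ be the binary icosahedral group, with its invariants $p_{12}$ and $p_{20}$. The map $(\partial_yp_{12},-\partial_xp_{12})$ defines an equivariant self-map of $\mathbb P^1$ of degree $11$. Let $f$ be its second iterate.

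Pulling back the round metric by $f$ gives a solution on $(\mathbb P^1,\mathcal O(242))$, with an invariant class $\alpha$. The adjoint sections are the forms of degree $240$, and these include the independent invariants $p_{12}^{20}$ and $p_{20}^{12}$. So there is an invariant class $\beta$ independent of $\alpha$. Set
$$\Psi_\epsilon=\alpha^{\otimes n}+\epsilon\,\beta^{\otimes n}.$$
The group $G=\Gamma^n\rtimes S_n$ preserves $\Psi_\epsilon$ up to sign. Take for $H$ an invariant product metric.

The class $\Psi_0$ has a solution whose metric $\omega^0$ is the pull-back, by $f\times\dots\times f$, of the product of round spheres. Let $D^0$ be its divisor. Local Killing fields on $(S^2)^n$ extend globally. So on any connected open subset of $Y\setminus D^0$, the Killing potentials are the pull-backs of the first eigenfunctions. They form the $G$-module
$$\mathfrak k=\mathbb R^3_1\oplus\dots\oplus\mathbb R^3_n,$$
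which is irreducible and non-trivial.

By Proposition 3.4, $\Psi_0$ has only one invariant solution. By Lemma 3.3, $\Psi_\epsilon$ has an invariant solution for small $\epsilon$, with metric $\omega^\epsilon$ and divisor $D^\epsilon$. Moreover $\omega^\epsilon\to\omega^0$ smoothly away from $D^0$.

Suppose that $\Psi_\epsilon$ is not stable for a sequence of non-zero $\epsilon\to0$. Then its solution is not unique. By Proposition 3.4, the $G$-module $\mathfrak k^\epsilon$ of Killing potentials on $Y\setminus D^\epsilon$ is non-zero.

Fix a connected invariant open set $U\Subset Y\setminus D^0$. The $2$-jet of a Killing potential satisfies a linear differential equation along paths, with coefficients given by the metric and its curvature. Together with interior elliptic estimates, this shows that $L^2(U)$-orthonormal bases of $\mathfrak k^\epsilon$ subconverge smoothly on $\overline U$. The limit spans a non-zero submodule of $\mathfrak k$, hence all of $\mathfrak k$. Thus orthogonal projection gives equivariant isomorphisms $\mathfrak k\cong\mathfrak k^\epsilon$ which tend to the identity.

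The space $\mathfrak k^\epsilon$ is closed under the Poisson bracket, which is equivariant. For $i\ne j$, the $\Gamma^n$-module $\mathbb R_i^3\otimes\mathbb R_j^3$ is irreducible and does not occur in $\mathfrak k$. So different summands commute. On each summand the bracket is a multiple of the cross product, and the multiple is non-zero by convergence. Hence $\mathfrak k^\epsilon\cong\mathfrak{su}(2)^n$, with moment maps $\mu_i:Y\setminus D^\epsilon\to\mathbb R^3$.

On $U$, the Hamiltonian fields of the $i$-th summand span a subspace which, by convergence, contains a symplectic plane. These $n$ subspaces are symplectically orthogonal, so each is exactly a plane. Thus $d\mu_i$ has rank two, its image is tangent to a sphere, and $|\mu_i|$ is constant.

So $(\mu_1,\dots,\mu_n)$ is a local diffeomorphism to $(S^2)^n$ which carries our Killing fields to the rotations. The isotropy torus has distinct weights on the $n$ factors. Hence a rotation-invariant Kähler structure is a product of round ones. With suitable orientations, the $\mu_i$ are therefore holomorphic maps to $\mathbb P^1$, and
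$$\omega^\epsilon=\sum c_i\,\mu_i^*\omega_{FS},\qquad c_i>0 .$$
By analyticity this holds on all of $Y\setminus D^\epsilon$.

Since $\omega^\epsilon\le C\omega$, each $\mu_i$ is Lipschitz and extends holomorphically to $Y$. A holomorphic map $Y\to\mathbb P^1$ factors through one projection, because the pulled back class has square zero. So $\omega^\epsilon$ is a product metric. By (2.3.1a) its section is a decomposable tensor, and by (2.3.1b) so is $\Psi_\epsilon$. This is false for $\epsilon\ne0$ and $n\ge2$. ∎

Fix such a class $\Psi$, and fix $0<\epsilon_0<1$ with $\mathcal D_\Psi\ge\epsilon_0J-C$.

**Lemma 4.3.** *Let $(e_l)$ be a basis of $H^0(Y,mM)$, with real weights $\chi_l$ of mean $\bar\chi$. Suppose that*
$$\kappa=(1-\epsilon_0)\bar\chi+\epsilon_0\max\chi_l>0.$$
*Then some $s$ with $\Psi(s)\neq0$ is square integrable for the weight*
$$\inf_{r>0}\frac1m\log\sum_le^{mr\chi_l}|e_l|^2.\tag{4.1.1}$$

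*Proof.* Let $u_r$ be the function under the infimum. Changing the reference metric affects only additive constants, so we may assume $u_0=0$. Then $u_r$ is a ray with $T=\max\chi_l$.

The homogeneous metric on $mM$ is balanced, by Schur's lemma. By [Do], the energy of the Fubini–Study potential of a basis is therefore bounded below over all bases of fixed determinant. This gives $E(u_r)\ge r\bar\chi-C$. Coercivity now gives $\mathcal L(u_r)\ge\kappa r-C$.

If there were no such $s$, Lemmas 3.7 and 3.5 with $x_0=0$ and $x=\kappa/2$ would give $\mathcal L(u_r)\le\kappa r/2+C$. ∎

### §4.2 Stability of a very general class

Put $a_n=8^{-n}/4$, and fix $0<\gamma<a_n\epsilon_0/6$. By Proposition 3.6, Theorem 4.1(1) follows from the next result.

**Proposition 4.4.** *For $k$ large and $\Phi$ outside a countable union of algebraic hypersurfaces, $\mathcal D_\Phi-\frac\gamma4J$ is bounded below.*

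*Proof.* *Step 1: the degeneration.* Choose an affine neighbourhood $U$ of a point $o\in X$, a frame of $L_0$ on $U$, and étale coordinates $z:U\to\mathbb A^n$ with $z^{-1}(0)=\{o\}$. Let $\Delta$ be the Okounkov body of $L_0$ for lexicographic leading exponents. Its volume is $L_0^n/n!$. If $K$ is a compact subset of its interior and $k$ is large, every lattice point of $kK$ is the leading exponent of a section of $L$ ([LM], [KK]).

So for large $k$ there is a finite set $\Lambda\subset\mathbb N^n$ such that the union $Q$ of the cubes $Q_j=dj+[0,d]^n$, $j\in\Lambda$, has two properties. Its volume is at least $(1-\gamma)L^n/n!$. And each lattice point $\alpha\in Q$ has a section $\sigma_\alpha=z^\alpha+(\text{higher terms})$ of $L$.

Let $q$ be the convex function on $\mathbb R^n$ with $q(0)=0$ and gradient $j$ on $dj+[0,d]^n$, for all $j\in\mathbb Z^n$. There are integers $c_j\ge0$ with
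$$q(\alpha)-j\cdot\alpha+c_j\ge0,\quad\text{with equality exactly on }Q_j .$$
Take $w=(R^n,\dots,R)$ with $R$ a large integer, and put $w_j=w-j$. For each $j\in\Lambda$, the weight $w_j$ is positive, and $z^\alpha$ is the unique term of least weight in $\sigma_\alpha$. Under the substitution $z=t^{w_j}\zeta$, taken componentwise,
$$t^{c_j}\cdot t^{q(\alpha)-w\cdot\alpha}\sigma_\alpha=t^{q(\alpha)-j\cdot\alpha+c_j}\big(\zeta^\alpha+O(t)\big).\tag{4.2.1}$$

Glue copies of $(\mathbb C^*)^n\times\mathbb C$, with coordinates $(\zeta,t)$, along $t\ne0$ by these substitutions. The result is a smooth toric variety $\mathcal T$. It is quasi-projective, since any finite set of rational rays belongs to a projective fan. Put $\mathcal X=U\times_{\mathbb A^n}\mathcal T$.

The variety $\mathcal X$ is smooth over the $t$-line. Its fibres over $t\ne0$ are Zariski open in $X$, and its central fibre is a disjoint union of tori $Y_j^\circ$, $j\in\Lambda$. Extend $L$ over $\mathcal X$ by using $t^{-c_j}$ times the given frame near $Y_j^\circ$. We identify $Y_j^\circ$ with the open torus of $Y$, and $Q_j$ with the polytope of $M$.

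For each lattice point $\beta\in mQ$, choose a decomposition $\beta=\alpha_1+\dots+\alpha_m$ into lattice points of a single cube. Define $\iota_t:\mathbb C^{mQ\cap\mathbb Z^n}\to H^0(mL)$ on basis vectors by
$$\iota_t(\beta)=\prod_it^{q(\alpha_i)-w\cdot\alpha_i}\sigma_{\alpha_i}.$$
For $t\ne0$ this map is injective, and its image $V_m$ does not depend on $t$. By (4.2.1), each $\iota_t(a)$ extends holomorphically over $\mathcal X$. Since cubes meet in faces, its restriction to $Y_j^\circ$ is
$$p_j(a)=\sum_{\beta\in mQ_j}a_\beta\zeta^\beta\in H^0(Y,mM).$$

The space $H^0(K_Y+M)$ has the basis $\zeta^\alpha d\zeta/\zeta$, with $\alpha$ an interior lattice point of the cube. Let $\Psi_\alpha$ be the values of $\Psi$ on this basis, translated to $Q_j$. For $s=\sum s_\alpha z^\alpha dz/z\in W$, define
$$\Phi_t(s)=\sum_{j\in\Lambda}\ \sum_{\alpha\in\mathrm{int}\,Q_j}\Psi_\alpha\,t^{c_j+w_j\cdot\alpha}s_\alpha.\tag{4.2.2}$$
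Here $t^{c_j+w_j\cdot\alpha}s_\alpha$ is the Laurent coefficient of $s$ in the $j$-th chart.

Finitely many of the $s_\alpha$ determine $s$. So there is an integer $N_0$ such that $t^{N_0}s_t\to0$ in $W$ whenever the sections $s_t$ stay bounded on the unit torus of some chart as $t\to0$.

*Step 2: spreading out a destabilizing subpair.* Let $\Bbbk\subset\mathbb C$ be a countable algebraically closed field over which $X$, $L$ and the $\sigma_\alpha$ are defined. Let $\Phi$ lie on no hypersurface defined over $\Bbbk$, and suppose that the proposition fails for $\Phi$. By Proposition 3.8 and a rescaling, $\Phi$ has a weighted subpair with $T_1=1$ and $\theta_1\ge-\gamma$.

Filter $H^0(mL)$ by the function $\min_i(v_i/m-b_i)$. Its weights lie in $[-B,1]$, where $B=\max b_i$. Refine the induced filtration of $V_m$ to a complete flag $F_1\subset F_2\subset\cdots$, with weights $\chi_1\ge\chi_2\ge\cdots$. The pair $(\Phi,F_\bullet)$ has the following property.

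> $(*)$ The class has a weighted subpair such that $v_i\ge m(b_i+\chi_l)$ on $F_l$, for all $i$ and $l$.

With the numbers $\chi_l$ fixed, this property is invariant under $\mathrm{Aut}(\mathbb C/\Bbbk)$. So it holds at every $\Bbbk$-generic point of the $\Bbbk$-Zariski closure $Z$ of $(\Phi,F_\bullet)$ in $W^*\times\mathrm{Flag}(V_m)$. The projection $Z\to W^*$ is dominant, and hence smooth at the generic point $(\Phi,F_\bullet)$.

The curve $\Phi_t'=\Phi_t+t^{N_0}(\Phi-\Phi_1)$ passes through $\Phi$ at $t=1$. It is therefore dominated by an irreducible algebraic curve mapping to $Z$ and passing through $(\Phi,F_\bullet)$. All but countably many points of that curve are $\Bbbk$-generic in $Z$.

Complete and normalize the curve, and take a small disc about a point over $t=0$, with coordinate $\tau$ and $t=\tau^e$. The flags $\iota_t^{-1}F_\bullet(\tau)$ extend to $\tau=0$, since the flag variety is proper. Choose a holomorphic frame $a_l(\tau)$ adapted to them.

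*Step 3: one cube satisfies Lemma 4.3.* Let $\mathcal F^x$ be the span of the $a_l(0)$ with $\chi_l\ge x$. For each $j$, select from the vectors $p_j(a_l(0))$, in order, a basis of $H^0(Y,mM)$, keeping the weights $\chi_l$. It has $\dim p_j\mathcal F^x$ weights which are at least $x$. Let $\bar\chi_j$ and $\kappa_j$ be its invariants from Lemma 4.3.

Put $N=h^0(mL)$, $N'=\dim V_m$ and $N''=|\Lambda|(md+1)^n$. As $m\to\infty$, we have $N''/N'\to1$ and $\lim N'/N\ge1-\gamma$.

The map $\bigoplus p_j$ is injective. So the number of weights below $x$ in all the cubes together exceeds the corresponding number for $H^0(mL)$ by at most $N''-N'$. Integrating over $-B\le x\le1$ gives, for large $m$,
$$\frac1{|\Lambda|}\sum_j\bar\chi_j\ge1-\frac{1+\gamma}{1-\gamma}-o(1)\ge-3\gamma.\tag{4.2.3}$$
By Lemma 2.5, $\dim\mathcal F^{1/2}\ge(2a_n-\gamma-o(1))N$. Hence, for large $m$, a proportion at least $a_n$ of the cubes have a weight $\ge1/2$. Fix such an $m$.

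Suppose that all $\kappa_j\le0$. Then all $\bar\chi_j\le0$, and $\bar\chi_j\le-\epsilon_0/2$ for the cubes just mentioned. This contradicts (4.2.3) and the choice of $\gamma$. So some $\kappa_j$ is positive. Let $s$ be the section given by Lemma 4.3 on that cube.

*Step 4: extension.* Pull $\mathcal X$ back to the $\tau$-disc. Let $\psi$ be the weight (4.1.1) formed with all the sections $e_l=\iota_t(a_l(\tau))$. By Kiselman's minimum principle, it defines a semipositive singular metric on the extended bundle. On $Y_j^\circ$ it dominates the weight of the selected basis. So the form equal to $s$ on $Y_j^\circ$, and to zero on the other tori, is square integrable on the central fibre.

Choose an affine open subset of $\mathcal X$ meeting every torus. Its pull-back to the disc is Stein. On a Stein manifold smooth over a disc, the Ohsawa–Takegoshi theorem [OT] extends a square integrable adjoint form from the central fibre to a square integrable form on the total space. (The weight may be $-\infty$ on a component where the form is zero, as one sees by decreasing regularization.) We obtain an extension $s_\tau\wedge d\tau$. Being locally $L^2$, it extends holomorphically across the removed subvariety.

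For almost every $\tau$, the form $s_\tau$ is square integrable for $\psi_\tau$, and so belongs to $W$. For almost every $\tau$ we also have $(*)$. In that case, let $v_i=c\,\mathrm{ord}_F$ be a member of the subpair, with $F=\{z=0\}$ locally. Putting $r=-c^{-1}\log|z|^2$ in (4.1.1) gives
$$\psi_\tau\le(b_i/c)\log|z|^2+C .$$
Integrability then forces $v_i(s_\tau)+A(v_i)>b_i$. Hence $\Phi_t'(s_\tau)=0$ for almost every $\tau$.

As $\tau\to0$, however, $s_\tau$ converges to $s$ on the unit torus of the $j$-th chart, and to zero on the others. By (4.2.2) and the choice of $N_0$, we get $\Phi_t'(s_\tau)\to\Psi(s)\ne0$. This is a contradiction. ∎

### §4.3 Smoothness of the divisor

Let $\Omega\subset W^*$ be the open set of stable classes, and let $(u_\Phi,s_\Phi)$ be the solution for $\Phi\in\Omega$. Put
$$\mathcal N(\Phi)=\min\mathcal D_\Phi=-E(u_\Phi).$$

**Lemma 4.5.** *The function $\mathcal N$ is plurisubharmonic and locally $C^{1,1}$ on $\Omega$, and $d\mathcal N_\Phi(\Xi)=2\,\mathrm{Re}\,\Xi(s_\Phi)$.*

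*Proof.* Let $\Phi_\tau$, $|\tau|\le1$, be a holomorphic disc in $\Omega$. Approximate the continuous family $u_{\Phi_\tau}$, $|\tau|=1$, uniformly by a smooth family of Kähler potentials. Let $U_\tau$ be the Perron solution of the homogeneous Monge–Ampère equation over the disc with these boundary values. It attains them uniformly, and $E(U_\tau)$ is harmonic. By (P3), $\mathcal D_{\Phi_\tau}(U_\tau)$ is subharmonic. It dominates $\mathcal N(\Phi_\tau)$ and approximates it on the boundary. So $\mathcal N$ is plurisubharmonic.

Locally, $\mathcal N$ is the infimum of the uniformly smooth functions $\log\|\cdot\|^2_{u_\Phi}-E(u_\Phi)$. Its real Hessian is thus bounded above and has non-negative trace, so it is bounded. The function indexed by $\Phi$ touches $\mathcal N$ at $\Phi$, which gives the derivative. ∎

**Lemma 4.6.** *Let $k$ be large, let $\Phi$ be as in Proposition 4.4, and let $x\in X$. Put $\Phi_w=\Phi+w\,\mathrm{ev}_x$. Then $\mathcal N(\Phi_w)$ cannot be constant along a sequence of stable classes with $|w|\to\infty$.*

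*Proof.* Take $H$ to be the $k$-th power of a positively curved metric on $L_0$, and let $lL_0$ be very ample. Let $\psi=2n\log\sum|\sigma_i|^2$, where the $\sigma_i$ span the sections of $lL_0$ vanishing at $x$. Normalize so that $\psi\le0$, and put $g_R=\max(\psi,-2R)$.

We have $\omega_{g_R}\ge(1-2nl/k)\,\omega$. With $\kappa=4n^2l/k$, it follows that
$$d_1(0,g_R)=-E(g_R)\le-\int g_R\,\mathrm{MA}(g_R)\le\kappa R+C.$$
On the ball $|z|^2\le e^{-R/n}$ about $x$ we have $g_R\le-2R+C$. The mean value inequality gives $\log\|\mathrm{ev}_x\|_{g_R}^2\le-R+C$.

Suppose that $\mathcal N$ is constant along such a sequence, and let $u_w$ be the solutions. Below, $C$ is independent of $w$. The energy $E(u_w)$ is constant and $\|\Phi_w\|_{u_w}=1$. Since $\mathrm{ev}_x\ne0$ for large $k$, (P1) forces $T=\sup u_w\to\infty$. From $\|\Phi\|^2_{u_w}\le Ce^T$ we get $\log\|w\,\mathrm{ev}_x\|^2_{u_w}\le T+C$.

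Let $u'$ be the point at the fraction $T/R$ of the geodesic from $u_w$ to $g_R$, with $R$ very large depending on $w$. By (P3),
$$\log\|\Phi_w\|^2_{u'}\le1,\qquad\log\|w\,\mathrm{ev}_x\|_{u'}^2\le C,\qquad d_1(u_w,u')\le\kappa T+1 .$$
Hence $\|\Phi\|_{u'}\le C$, and so $\mathcal D_\Phi(u')\le\kappa T+C$. On the other hand, (2.4.1) and Proposition 4.4 give
$$\mathcal D_\Phi(u')\ge\tfrac\gamma4(C_n^{-1}-\kappa)T-C .$$
Once $\kappa$ is smaller than a constant depending only on $n$, this is a contradiction as $T\to\infty$. ∎

*Proof of Theorem 4.1(2).* Smoothness of the divisor is an open condition, so it suffices to find one such class. Suppose that every $s_\Phi$ has a singular divisor, and let $\Sigma\subset W$ be the Zariski closure of $\{s_\Phi:\Phi\in\Omega\}$.

Apply generic smoothness to the variety of pairs $(s,x)$ with $s\in\Sigma$ and $x$ a singular point of $\mathrm{div}\,s$. Differentiating $s(x)=0$ along this variety gives $\dot s(x)=0$. So there is a dense Zariski open set $\Sigma^\circ$ of smooth points of $\Sigma$ such that each $s\in\Sigma^\circ$ has a zero $x$ with $\mathrm{ev}_x$ conormal to $\Sigma$ at $s$.

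We claim that if $s_\Phi\in\Sigma^\circ$ and $\Xi$ is conormal to $\Sigma$ there, then
$$s_{\Phi+w\Xi}=s_\Phi\quad\text{for small }w\in\mathbb C.\tag{4.3.1}$$
Choose a local holomorphic function $F$ vanishing on $\Sigma$, with $dF=\Xi$ at $s_\Phi$. By Lemma 4.5, $\xi(\Phi')=dF_{s_{\Phi'}}\in W^*$ is a Lipschitz vector field. Differentiate $F(s_{\Phi'})=0$ in a direction $\Theta$, and use the symmetry of the Hessian of $\mathcal N$. Almost everywhere,
$$0=\mathrm{Re}\,\xi(\partial_\Theta s)=\mathrm{Re}\,\Theta(\partial_\xi s)\quad\text{for all }\Theta .$$
Thus $\partial_\xi s=0$ almost everywhere. The flow of $\xi$ is bi-Lipschitz, so $s$ is constant on almost every trajectory, and by continuity on all of them. The trajectories are therefore straight lines. Replacing $F$ by $e^{i\vartheta}F$ gives (4.3.1).

The set of $\Phi\in\Omega$ with $s_\Phi\in\Sigma^\circ$ is open and non-empty. Choose in it a class as in Proposition 4.4, and let $x$ be the associated zero. The classes $\Phi_w=\Phi+w\,\mathrm{ev}_x$ are stable for all but countably many $w$, so the stable values of $w$ form a connected open set. By (4.3.1) and continuity, $s_{\Phi_w}=s_\Phi$ on all of it. As $s_\Phi(x)=0$, Lemma 4.5 shows that $\mathcal N(\Phi_w)$ is constant there. This contradicts Lemma 4.6. ∎

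## References

[AH] J. Alexander, A. Hirschowitz, *Polynomial interpolation in several variables*, J. Algebraic Geom. 4 (1995).

[BGY] S. Bao, Q. Guan, Z. Yuan, *A note on ξ-Bergman kernels*, arXiv:2212.01561.

[Be] R. Berman, *Analytic torsion, vortices and positive Ricci curvature*, arXiv:1006.2988.

[BBEGZ] R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Kähler–Einstein metrics and the Kähler–Ricci flow on log Fano varieties*, J. reine angew. Math. 751 (2019).

[BBGZ] R. Berman, S. Boucksom, V. Guedj, A. Zeriahi, *A variational approach to complex Monge–Ampère equations*, Publ. Math. IHÉS 117 (2013).

[BBJ] R. Berman, S. Boucksom, M. Jonsson, *A variational approach to the Yau–Tian–Donaldson conjecture*, J. Amer. Math. Soc. 34 (2021).

[B1] B. Berndtsson, *Curvature of vector bundles associated to holomorphic fibrations*, Ann. of Math. 169 (2009).

[B2] B. Berndtsson, *A Brunn–Minkowski type inequality for Fano manifolds and some uniqueness theorems in Kähler geometry*, Invent. Math. 200 (2015).

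[BlJ] H. Blum, M. Jonsson, *Thresholds, valuations, and K-stability*, Adv. Math. 365 (2020).

[BL] H. Blum, Y. Liu, *Openness of uniform K-stability in families of Q-Fano varieties*, Ann. Sci. Éc. Norm. Supér. 55 (2022).

[BEGZ] S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Monge–Ampère equations in big cohomology classes*, Acta Math. 205 (2010).

[BFJ] S. Boucksom, C. Favre, M. Jonsson, *Valuations and plurisubharmonic singularities*, Publ. RIMS 44 (2008).

[BoJ] S. Boucksom, M. Jonsson, *A non-Archimedean approach to K-stability, II*, J. reine angew. Math. 805 (2023).

[BGP] S. Bradlow, O. García-Prada, *Higher cohomology triples and holomorphic extensions*, arXiv:alg-geom/9506014.

[CDS] X. Chen, S. Donaldson, S. Sun, *Kähler–Einstein metrics on Fano manifolds, I–III*, J. Amer. Math. Soc. 28 (2015).

[Da] T. Darvas, *The Mabuchi geometry of finite energy classes*, Adv. Math. 285 (2015).

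[DZ] T. Darvas, K. Zhang, *Twisted Kähler–Einstein metrics in big classes*, arXiv:2208.08324.

[DUW] G. Daskalopoulos, K. Uhlenbeck, R. Wentworth, *Moduli of extensions of holomorphic bundles on Kähler manifolds*, Comm. Anal. Geom. 3 (1995).

[Do] S. Donaldson, *Scalar curvature and projective embeddings, II*, Q. J. Math. 56 (2005).

[JMR] T. Jeffres, R. Mazzeo, Y. Rubinstein, *Kähler–Einstein metrics with edge singularities*, Ann. of Math. 183 (2016).

[KK] K. Kaveh, A. Khovanskii, *Newton–Okounkov bodies, semigroups of integral points, graded algebras and intersection theory*, Ann. of Math. 176 (2012).

[Ko] S. Kołodziej, *The complex Monge–Ampère equation*, Acta Math. 180 (1998).

[KSY] J. Kryczka, A. Sheshmani, S.-T. Yau, *A Donaldson–Uhlenbeck–Yau correspondence for objects of the derived category*, arXiv:2612.39564.

[LM] R. Lazarsfeld, M. Mustață, *Convex bodies associated to linear series*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

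[LSX] L. Li, J. Song, B. Xu, *Irreducible cone spherical metrics and stable extensions of two line bundles*, arXiv:2001.08872.

[NS] M. S. Narasimhan, C. S. Seshadri, *Stable and unitary vector bundles on a compact Riemann surface*, Ann. of Math. 82 (1965).

[OT] T. Ohsawa, K. Takegoshi, *On the extension of L² holomorphic functions*, Math. Z. 195 (1987).

[RWN] J. Ross, D. Witt Nyström, *Analytic test configurations and geodesic rays*, J. Symplectic Geom. 12 (2014).

[Wa] Y. Wang, *A remark on $C^{2,\alpha}$-regularity of the complex Monge–Ampère equation*, arXiv:1111.0902.

[WN1] D. Witt Nyström, *Monotonicity of non-pluripolar Monge–Ampère masses*, Indiana Univ. Math. J. 68 (2019).

[WN2] D. Witt Nyström, *Okounkov bodies and the Kähler geometry of projective manifolds*, arXiv:1510.00510.

[Y] S.-T. Yau, *On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation, I*, Comm. Pure Appl. Math. 31 (1978).
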